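\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}

\title[Translators with prescribed tip curvature]{Noncollapsed translators with prescribed tip curvature in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study whether a noncollapsed translator in $\R^{n+1}$ is determined by its principal curvatures at the tip. For every $k$ we prove that this is the case whenever the largest of these curvatures has multiplicity at least $n-k$ and $n\geq n_0(k)$. More precisely, the tip curvature map is a homeomorphism from the space of such translators, modulo rotations, to a $k$-simplex. This settles the uniqueness question for the $k$-parameter families of Hoffman-Ilmanen-Martin-White in all but finitely many dimensions. It had been settled before only for one parameter. The main step is a growth estimate for differences of translators and for solutions of the linearized translator equation. We prove it by sending the dimension to infinity, which turns the equation into the heat equation in $k$ variables. The estimate also yields Lipschitz stability and a sharp Liouville theorem.
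\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about convex entire solutions $\phi:\R^n\to\R$ of the translator equation
\begin{equation}\label{eq_trans}
a(D\phi):D^2\phi=1,\qquad\textrm{where}\quad a(p)=\delta-\frac{p\otimes p}{1+|p|^2},
\end{equation}
and about its linearization
\begin{equation}\label{eq_lin}
L_\phi u:=\tfrac{d}{dt}\big|_{t=0}\;a(D\phi+tDu):(D^2\phi+tD^2u)=0.
\end{equation}
The graphs of these solutions are the noncollapsed translators in $\R^{n+1}$ \cite{BLL,BN}. They are the translating models for singularities of mean-convex mean curvature flow \cite{HK}. After a rigid motion and scaling we can assume that $\phi(0)=0$ and $D\phi(0)=0$, and we write $\cS$ for the space of all solutions normalized in this way, with the smooth topology. The \emph{tip curvature map} assigns to $\phi\in\cS$ the principal curvatures of its graph at the origin,
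\[
\kappa(\phi)=(\kappa_1,\ldots,\kappa_n),\qquad 0\leq\kappa_1\leq\ldots\leq\kappa_n,\qquad \kappa_1+\ldots+\kappa_n=1.
\]
These are the eigenvalues of $D^2\phi(0)$.

Wang \cite{Wang} showed that for $n=2$ the space $\cS$ consists of the bowl alone, and that for $n\geq 3$ it contains solutions without rotational symmetry. Hoffman-Ilmanen-Martin-White \cite{HIMW} then constructed translators with arbitrary prescribed tip curvatures. Their examples are entire when the two largest curvatures agree, and they come in families parametrized by the simplices
\[
\Delta_k=\big\{0\leq\kappa_1\leq\ldots\leq\kappa_k\leq\kappa_{k+1}=\ldots=\kappa_n,\ \ \kappa_1+\ldots+\kappa_n=1\big\},
\]
where $k\leq n-2$. The vertices of $\Delta_k$ correspond to $\R^j\times\mathrm{Bowl}_{n-j}$ for $0\leq j\leq k$. The construction left open whether the tip curvatures determine the translator. Some assumption like noncollapsing is needed here, in view of the translators with polygonal symmetry in slabs from \cite{BLT}.

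For the one-parameter family in $\R^4$, Choi-Haslhofer-Hershkovits \cite{CHH1,CHH2} gave a positive answer. Their proof combines a fine analysis at infinity, a Fredholm theory for $L_\phi$, and a Rad\'o-type argument. The last ingredient uses that the problem has only two independent variables, so it is restricted to $k=1$. More recently, Bamler-Lai \cite{BL1,BL2} classified noncollapsed translators in all dimensions in terms of a matrix that is read off from an expansion at infinity (see also \cite{CDZ} for ancient ovals). Their theorem does not say how this matrix is related to the curvature at the tip.

Our main result gives a positive answer for any number of parameters, provided the dimension is large. We set $\cS_k:=\kappa^{-1}(\Delta_k)$. As we will see, $\cS_k$ is exactly the class of uniformly $(k+2)$-convex elements of $\cS$.

\begin{theorem}[classification]\label{thm_main}
For every $k\geq1$ there exists $n_0(k)<\infty$ with the following significance. If $n\geq n_0(k)$, then for every $\kappa\in\Delta_k$ there is, up to rotation, exactly one $\phi\in\cS$ with tip curvatures $\kappa$. Moreover, the tip curvature map
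\[
\kappa:\cS_k/\mathrm{O}(n)\to\Delta_k
\]
is a homeomorphism.
\end{theorem}

In fact, uniqueness holds in a quantitative form:

\begin{theorem}[stability]\label{thm_stab}
If $n\geq n_0(k)$, then all $\phi,\tilde\phi\in\cS_k$ satisfy
\[
|\tilde\phi(X)-\phi(X)|\leq C(n)\,\big|D^2\tilde\phi(0)-D^2\phi(0)\big|\,(1+|X|)^{5/2}\qquad\textrm{for all }X\in\R^n.
\]
\end{theorem}

As an immediate consequence we obtain:

\begin{corollary}[symmetry]
If $n\geq n_0(k)$, then the symmetries of $\phi\in\cS_k$ in $\mathrm{O}(n)$ are exactly the orthogonal maps that commute with $D^2\phi(0)$.
\end{corollary}

We also obtain a sharp result for the linearized equation. Every $\phi\in\cS_k$ is, in suitable coordinates $X=(x,z)\in\R^k\times\R^{n-k}$, rotationally symmetric in $z$. Denote by $\cJ_\phi$ the space of all entire solutions of $L_\phi u=0$ that are rotationally symmetric in $z$ and satisfy $u=O(|X|^{5/2})$ at infinity.

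\begin{theorem}[Liouville theorem]\label{thm_liouville}
Let $n\geq n_0(k)$ and $\phi\in\cS_k$. Then $u\in\cJ_\phi$ is determined by the second order Taylor polynomial of $u(\cdot,0)$ at the origin. If $0<\kappa_1$ and $\kappa_k<\kappa_n$, then every polynomial of degree at most two occurs, so that $\dim\cJ_\phi=\binom{k+2}{2}$. In this range the translators depend in a $C^1$ fashion on the matrix $D_x^2\phi(0)$.
\end{theorem}

Let us say clearly what is not proved here. The threshold $n_0(k)$ comes from a compactness argument, and we do not compute it. For $k\geq 2$ and $n<n_0(k)$, and in particular for the two-parameter family in $\R^5$, the uniqueness question remains open.

\subsection{The equation in high dimensions}
Set $q=n-k-1$, and write
\begin{equation}\label{eq_coords}
r=|z|,\qquad \rho=\frac{r^2}{2q},\qquad \|X\|=(|x|^2+\rho)^{1/2}.
\end{equation}
On functions of $x$ and $\rho$ the Laplacian of $\R^n$ is
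\[
\Delta_x+\big(1+\tfrac1q\big)\partial_\rho+\tfrac{2\rho}{q}\partial_\rho^2,
\]
which for large $q$ is close to the heat operator, with $-\rho$ as time. We will show that the same is true for $L_\phi$. Crucially, this holds at all scales at once, and uniformly over $\cS_k$.

Now, the difference of two translators grows at most quadratically. If their Hessians at the tip agree, then it also vanishes to third order at the origin. For the heat equation these two properties force a solution to vanish. The advantage of this approach is that it needs no expansion at infinity. The difficulty is that the limit $q\to\infty$ is singular, and that near the axis $\{\rho=0\}$ the equation does not resemble the heat equation.

\subsection{Estimates for the linearized translator equation}
We call $\phi\in\cS_k$ \emph{admissible} if the last $n-k$ coordinate directions belong to the eigenvalue $\kappa_n$ of $D^2\phi(0)$. Such a $\phi$ is a function of $x$ and $\rho$, see Section \ref{sec_prelim}. We treat the nonlinear and the linear problem together.

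\begin{definition}[variation]
A \emph{variation} of an admissible $\phi$ is either a difference $u=\tilde\phi-\phi$, where $\tilde\phi$ is admissible as well, or an element $u\in\cJ_\phi$.
\end{definition}

Our main estimate is the following:

\begin{theorem}[growth estimate]\label{thm_growth}
For every $k\geq 1$ there exist $q_0,C<\infty$, such that for $q\geq q_0$ every variation $u$ of an admissible translator satisfies
\[
\sup_{\|X\|\leq R}|u|\leq C\Big(\frac RL\Big)^{5/2}\sup_{\|X\|\leq L}|u|\qquad\textrm{for all }0<L\leq R.
\]
\end{theorem}

The proof has three ingredients. In Section \ref{sec_apriori} we derive curvature estimates with explicit dependence on the dimension. In Section \ref{sec_cyl} we pass to cylindrical gauge and obtain compactness away from the axis. In Section \ref{sec_barrier} we prove a barrier estimate that propagates smallness to the axis. These are combined in Section \ref{sec_growth}, and the remaining theorems are deduced in Section \ref{sec_nonlinear}.

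Several of our tools have a history. The curvature estimates are versions of the cylindrical and gradient estimates of Huisken-Sinestrari \cite{HS}, see also \cite{Langford}. The device of turning a degenerating elliptic equation into a uniformly parabolic one, by adding a redundant variable, is taken from \cite{CHH1,CHH2}. Our barrier estimate plays a role similar to that of the inner-outer estimate in \cite{CHH2}. Deriving an estimate from a Liouville theorem by blowup goes back to Simon \cite{Simon}, and the heat equation appears as a high-dimensional limit of elliptic equations in \cite{Perelman,Davey}.

\section{Notation and preliminaries}\label{sec_prelim}

For $\phi\in\cS$ let $M=\mathrm{graph}(\phi)$ and $W=\sqrt{1+|D\phi|^2}$. The upward unit normal is $\nu=(-D\phi,1)/W$, the second fundamental form is $A=D^2\phi/W$, and the mean curvature is $H=1/W$. The hypersurfaces $M+te_{n+1}$ move by mean curvature flow. We will use the following standard facts.

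\begin{theorem}[noncollapsed flows \cite{BLL,BN,HK,CM,Stone}]\label{thm_HK}
For $\phi\in\cS$ the flow $M+te_{n+1}$ is noncollapsed, and $|\nabla A|\leq C(n)H^2$. Given any sequence of points on $M$, the flows rescaled so that $H=1$ at these points subconverge smoothly to an ancient, convex, noncollapsed flow with $H>0$. Every flow of the latter kind has a unique tangent flow at $-\infty$, which is a round cylinder $\R^l\times S^{n-l}$. The entropy of the flow equals the entropy of this cylinder, which is strictly increasing in $l$.
\end{theorem}

For a translator the axis of this cylinder contains $e_{n+1}$. We denote by $E(\phi)\subset\R^n$ the subspace of dimension $n-l+1$ that is spanned by the spherical factor.

\begin{theorem}[Bamler-Lai \cite{BL1,BL2}]\label{thm_BL}
Let $\phi\in\cS$ and $E=E(\phi)$.
\begin{enumerate}
\item The function $\phi$ is invariant under $\mathrm{O}(E)$, and under the reflections in $n$ mutually orthogonal hyperplanes through the origin. In particular, $\phi$ is even.
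\item There is a homeomorphism $\mathsf Q$ from $\{\psi\in\cS: E(\psi)=E\}$ to the cone of nonnegative symmetric forms on $E^\perp\subset\R^n$. The number of lines that $\psi$ splits off equals $\dim\ker\mathsf Q(\psi)$.
\item If $\phi$ splits off no line and $|X_i|\to\infty$, then every limit at the points over $X_i$, in the sense of Theorem \ref{thm_HK}, is $\R^l\times S^{n-l}$ or $\R^{l-1}\times\mathrm{Bowl}$, with spherical factor parallel to $E$.
\end{enumerate}
\end{theorem}

Items (1) and (2) are stated in \cite[Section 1.2]{BL2}. Item (3) follows from \cite[Section 1.3]{BL1}. There, $\mathsf Q$ is defined for all asymptotically cylindrical flows, and is shown to be continuous, translation invariant and homogeneous under scaling. As long as $\mathsf Q$ stays bounded, nonflat limits keep the same tangent flow at $-\infty$, and if $\mathsf Q\to0$ they are cylinders or bowls times a Euclidean factor. So one only needs that $H(X_i)\to0$. If this failed, the limit would be a translator that contains a line and has the same invariant as $M$ up to scaling, contradicting (2).

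Let us first observe that $E(\phi)$ can be read off at the tip. This holds in every dimension.

\begin{proposition}[tip multiplicity]\label{prop_mult}
For every $\phi\in\cS$, the space $E(\phi)$ is the eigenspace of the largest eigenvalue of $D^2\phi(0)$. In particular, $\phi\in\cS_k$ if and only if $l\leq k+1$.
\end{proposition}

\begin{proof}
After splitting off all lines we can assume that $M$ is strictly convex. By Theorem \ref{thm_BL}(1) there are coordinates, each in $E$ or in $E^\perp$, such that $\phi$ is even in every one of them. Let $y$ be a coordinate in $E^\perp$ and $\zeta$ a coordinate in $E$. We have to show that $\phi_{yy}(0)<\phi_{\zeta\zeta}(0)$. Consider the solution
\[
J=y\phi_\zeta-\zeta\phi_y
\]
of $L_\phi J=0$ that comes from rotating $M$. It vanishes on the boundary of the wedge $\{y>0,\zeta>0\}$.

We claim that $J>0$ in this wedge outside a compact set. To see this, let $|X_i|\to\infty$ in the wedge, and pass to a limit $N$ as in Theorem \ref{thm_BL}(3). Since $N$ splits off no direction of $E$, the rescaled axes of rotation converge. The quantity $\phi_\zeta/\zeta$ is the rotational principal curvature divided by $H$, so at $X_i$ it converges to a positive number. It remains to check that $|\phi_y/y|=|\nu_y|/(yH)$ tends to zero. This is clear if $yH\to\infty$. Otherwise, along a subsequence, the rescaled hyperplanes $\{y=0\}$ converge to a hyperplane of symmetry of $N$. Its normal is orthogonal to $E$ and, in the case of the bowl, to the direction of translation. Hence $N$ splits off the $y$-direction, so $\nu_y\to0$ smoothly. Since $\nu_y$ vanishes on $\{y=0\}$, the mean value theorem gives $\nu_y/(yH)\to0$.

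By the maximum principle we infer that $J>0$ in the whole wedge. As $J$ is analytic, it has a leading Taylor term $P$ at the origin. This is a homogeneous harmonic polynomial, odd in $y$ and in $\zeta$, and nonnegative in the wedge. Thus $P$ is not orthogonal to $y\zeta$ on the unit sphere, and so it has degree two. Since $J=(\phi_{\zeta\zeta}(0)-\phi_{yy}(0))\,y\zeta+O(|X|^3)$, this proves the proposition.
\end{proof}

From now on we fix $k\geq1$, use the notation \eqref{eq_coords}, and assume that $q=n-k-1\geq 2k+9$. By the above, an admissible $\phi$ is a function of $x$ and $\rho$ that is even in $x$. Constants $C$ depend only on $k$ unless indicated otherwise. In particular, they are independent of $q$.

\section{A priori estimates}\label{sec_apriori}

\subsection{Curvature estimates}

\begin{proposition}[pinching]\label{prop_pinch}
For $\phi\in\cS_k$ all principal curvatures lie in $[0,H/q]$.
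\end{proposition}

\begin{proof}
Let $\Lambda$ be the supremum of the largest principal curvature divided by $H$. By Theorem \ref{thm_HK} (noncollapsed flows) it is attained on a limit flow. In an evolving orthonormal frame the nonnegative tensor $S=\Lambda Hg-A$ satisfies $(\partial_t-\Delta)S=|A|^2S$. By the strong maximum principle \cite{Hamilton}, at some earlier time the kernel of $S$ is a parallel subbundle of rank $m\geq1$. Planes spanned by a vector in this kernel and a principal direction orthogonal to it have zero sectional curvature. So, by the Gauss equation, the other $n-m$ principal curvatures vanish. Hence $\Lambda=1/m$, and the limit flow splits off $\R^{n-m}$. Its entropy is at most that of $M$, which by Proposition \ref{prop_mult} (tip multiplicity) is at most that of $\R^{k+1}\times S^q$. Thus $n-m\leq k+1$, that is, $m\geq q$.
\end{proof}

In particular, the sum of the smallest $k+2$ principal curvatures is at least $H/q$. Conversely, uniform $(k+2)$-convexity passes to the tangent flow at $-\infty$ and gives $l\leq k+1$. This justifies the description of $\cS_k$ in the introduction.

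\begin{proposition}[gradient estimate]\label{prop_grad}
For $\phi\in\cS_k$ we have $|\nabla H|\leq \frac{2(k+2)}{q}H^2$.
\end{proposition}

\begin{proof}
Consider $G=\frac{1}{q-1}H^2-|A|^2$. By Proposition \ref{prop_pinch} (pinching) we have $H^2/n\leq|A|^2\leq H^2/q$, hence
\begin{equation}\label{eq_G}
\frac{H^2}{q^2}\leq G\leq\frac{(k+2)H^2}{q^2}.
\end{equation}
Using the inequality $|\nabla A|^2\geq\frac{3}{n+2}|\nabla H|^2$ from \cite{Huisken} and $q\geq 2k+9$, we get
\[
(\partial_t-\Delta)G=2|\nabla A|^2-\tfrac{2}{q-1}|\nabla H|^2+2|A|^2G\geq|\nabla A|^2+2|A|^2G.
\]
On the other hand, by the Bochner formula,
\[
(\partial_t-\Delta)|\nabla H|^2=-2|\nabla^2H|^2+2\langle\nabla(|A|^2H),\nabla H\rangle+2|A(\nabla H,\cdot)|^2.
\]
So wherever $\nabla H\neq0$ we have
\[
(\partial_t-\Delta)|\nabla H|\leq2|A|^2|\nabla H|+2H|A||\nabla A|.
\]
Now let $F=\sup|\nabla H|/G$, which we can assume to be positive. By Theorem \ref{thm_HK} (noncollapsed flows) it is finite and attained on a limit flow, on which all of the above inequalities still hold. At the maximum point we have $(\partial_t-\Delta)(|\nabla H|-FG)\geq0$, and therefore
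\[
F|\nabla A|\leq2H|A|\leq 2H^2/\sqrt q.
\]
Since $|\nabla A|\geq|\nabla H|/\sqrt n=FG/\sqrt n$, this yields $F^2\leq2\sqrt{n/q}\,H^2/G\leq4q^2$. Together with \eqref{eq_G} the assertion follows.
\end{proof}

\subsection{Profile estimates}

\begin{proposition}[profile estimates]\label{prop_profile}
Every admissible $\phi$ satisfies
\[
1-\frac{k+1}{q}\leq\phi_\rho\leq1,\qquad|\phi-\rho|\leq\frac Cq\|X\|^2,\qquad|D_x\phi|\leq\frac Cq\|X\|.
\]
\end{proposition}

\begin{proof}
There are $q$ rotational principal curvatures, each equal to $\phi_r/(rW)=\phi_\rho H/q$. They are at most $H/q$, and so are the other $k+1$ principal curvatures. Since all of them add up to $H$, this gives the first estimate. In particular, $\phi_\rho\geq1/2$.

Next, fix $h>0$ and a unit vector $e\in\R^k$. Let $V(\sigma)$ be the radius of the level set $\{\phi=h\}$ over $x=\sigma e$. Then $V_0:=V(0)\geq\sqrt{2qh}$, and $V'(0)=0$ since $\phi$ is even. The vector $T=e+V'\partial_r$ is tangent to the level set, so Proposition \ref{prop_pinch} (pinching) gives $D^2\phi(T,T)\leq|T|^2/q$. Differentiating the equation of the level set twice we obtain
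\[
0\leq-V''=\frac{D^2\phi(T,T)}{\phi_r}\leq\frac{2(1+V'^2)}{V}.
\]
Thus $|V''|\leq8/V_0$ as long as $|V'|\leq1$ and $V\geq V_0/2$, and so these two conditions persist for $\sigma\leq V_0/20$. Hence $\phi(x,0)\leq h$ whenever $|x|\leq\sqrt{2qh}/20$. This shows that $0\leq\phi(x,0)\leq200|x|^2/q$, and integrating in $\rho$ gives the second estimate.

Finally, by convexity, $D_x\phi\cdot e$ is bounded above by the difference quotient of $\phi$ in direction $e$ with increment $\|X\|$. So the third estimate follows from the second.
\end{proof}

\begin{corollary}[compactness]\label{cor_compact}
The space $\cS_k$ is compact.
\end{corollary}

\begin{proof}
The functions $\phi\in\cS_k$ are convex, and locally uniformly bounded by Proposition \ref{prop_profile} (profile estimates). Hence they are locally uniformly Lipschitz, and interior elliptic estimates give smooth subconvergence to an element of $\cS$. The condition $\kappa\in\Delta_k$ is closed.
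\end{proof}

\section{Transformation to cylindrical gauge}\label{sec_cyl}

Let $\phi$ be admissible. For $h>\phi(x,0)$ define $w(x,h)$ by $\phi(x,w(x,h))=h$, where the second argument of $\phi$ is $\rho$. The radius $V=\sqrt{2qw}$ is a function of the $k+1$ variables $(x,h)$. Setting
\[
P=(D_xw,w_h),\qquad N=|P|^2+\frac{2w}q,\qquad \gamma=\delta-\frac{DV\otimes DV}{1+|DV|^2}=\delta-\frac{P\otimes P}{N},
\]
the translator equation reads $V_h+\gamma:D^2V=q/V$. Since $D^2V=\frac qV\big(D^2w-\frac{P\otimes P}{2w}\big)$, this is equivalent to
\begin{equation}\label{eq_w}
w_h+\gamma:D^2w-\frac{|P|^2}{qN}=1.
\end{equation}
The principal curvatures of the profile, divided by $H$, are the eigenvalues of $-\gamma D^2V/V_h$. So Proposition \ref{prop_pinch} (pinching) says that $\gamma^{1/2}\big(D^2w-\frac{P\otimes P}{2w}\big)\gamma^{1/2}$ has operator norm at most $w_h/q\leq2/q$. As $\gamma(P,P)/(2w)=|P|^2/(qN)\leq1/q$, we obtain
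\begin{equation}\label{eq_D2w}
\|\gamma^{1/2}D^2w\,\gamma^{1/2}\|\leq3/q.
\end{equation}

Given any scale $R>0$ we now set
\[
\omega(\xi,s)=R^{-2}w(R\xi,R^2s).
\]
If $u=\tilde\phi-\phi$, we define its \emph{cylindrical variation} at scale $R$ by $v=\tilde\omega-\omega$. If $u\in\cJ_\phi$, we define it as $v=\frac{d}{dt}\big|_{t=0}\omega^t$, where $\omega^t$ is associated to $\phi+tu$. This makes sense on compact sets, and $v$ then solves the linearization of the equation for $\omega$.

Let $\Omega$ be a compact subset of $\R^k\times(0,\infty)$. By Proposition \ref{prop_profile} (profile estimates), for $q$ large depending only on $k$ and $\Omega$, the functions $\omega$ and $v$ are defined on $\Omega$, and there we have
\begin{equation}\label{eq_omega}
|\omega-s|+|\omega_s-1|+|D_\xi\omega|\leq C_\Omega/q.
\end{equation}
Moreover, applying the mean value theorem in $\rho$ to $\tilde\phi(x,\tilde w)=\phi(x,w)$, or differentiating this identity in the linear case, we get the transformation rule
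\begin{equation}\label{eq_rule}
u\big(R\xi,R^2\omega(\xi,s)\big)=-\big(1+O(1/q)\big)R^2v(\xi,s).
\end{equation}

\begin{proposition}[cylindrical variation]\label{prop_cyl}
Set $\eps=(q+R^2)^{-1}$, and write $\hat\partial_0=\sqrt\eps\,\partial_s$ and $\hat\partial_i=\partial_{\xi_i}$ for $1\leq i\leq k$. For $q$ large depending only on $k$ and $\Omega$, the cylindrical variation satisfies on $\Omega$ an equation
\begin{equation}\label{eq_v}
v_s+\sum_{i,j=0}^k\alpha_{ij}\hat\partial_i\hat\partial_jv+b\cdot D_\xi v+cv=0.
\end{equation}
Here, for some function $d$ with $C_\Omega^{-1}\leq d\leq C_\Omega$, we have
\[
|\alpha-\mathrm{diag}(d,1,\ldots,1)|+|b|+|c|\leq C_\Omega\, q^{-1/2}.
\]
The constant $C_\Omega$ is independent of $q$, $R$, $\phi$ and $u$.
\end{proposition}

\begin{proof}
Let $\beta=\eps R^2\in(0,1)$, and introduce
\[
\eta=\sqrt q\,D_\xi\omega,\qquad \hat N=(1-\beta)\omega_s^2+\beta(2\omega+|\eta|^2).
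\]
Then $N=\hat N/(1-\beta)$. Let $\Gamma$ be the diagonal matrix with entry $\sqrt\beta$ in the $h$-direction and entries $1$ in the $x$-directions. We have $\hat\partial^2\omega=\Gamma D^2w\,\Gamma$, and a direct computation gives $\gamma=\Gamma\ba\Gamma$, where for $1\leq i,j\leq k$,
\[
\ba_{ij}=\delta_{ij}-\frac{\beta\eta_i\eta_j}{\hat N},\qquad\ba_{0i}=-\frac{\sqrt{1-\beta}\,\omega_s\eta_i}{\hat N},\qquad\ba_{00}=\frac{2\omega+|\eta|^2}{\hat N}.
\]
Hence \eqref{eq_w} takes the form
\begin{equation}\label{eq_resc}
\omega_s+\ba:\hat\partial^2\omega-\frac{\mathbf b}{q}=1,\qquad\textrm{where}\quad\mathbf b=\frac{(1-\beta)\omega_s^2+\beta|\eta|^2}{\hat N}.
\end{equation}
By \eqref{eq_omega}, the triple $(\omega,\eta,\omega_s)$ is within $C_\Omega q^{-1/2}$ of $(s,0,1)$. In this range $\ba$ and $\mathbf b$ are smooth functions of the triple, with derivative bounds that are uniform in $\beta$. In particular, $\ba$ is within $C_\Omega q^{-1/2}$ of $\mathrm{diag}(d,1,\ldots,1)$, where $d=2s/(1-\beta+2\beta s)$, and so it is uniformly positive. Since $\ba\,\hat\partial^2\omega$ is conjugate to $\gamma D^2w$, the bound \eqref{eq_D2w} implies
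\[
|\hat\partial^2\omega|\leq C_\Omega/q.
\]
The same holds for $\tilde\omega$. Subtracting the two equations \eqref{eq_resc} gives
\[
v_s+\ba:\hat\partial^2v+(\tilde\ba-\ba):\hat\partial^2\tilde\omega-\tfrac1q(\tilde{\mathbf b}-\mathbf b)=0.
\]
By the mean value theorem, the last two terms are a linear combination of $v$, $v_s$ and $\sqrt q\,D_\xi v$ with coefficients bounded by $C_\Omega/q$. Dividing by the coefficient of $v_s$ we obtain \eqref{eq_v}. For $u\in\cJ_\phi$ we linearize \eqref{eq_resc} instead, and get the same bounds.
\end{proof}

\begin{corollary}[heat limit]\label{cor_heat}
Let $u_i$ be variations in dimensions $q_i\to\infty$, and let $R_i>0$ be arbitrary. Suppose that the functions $\hat u_i(\xi,s)=u_i(R_i\xi,R_i^2s)/S_i$ are locally uniformly bounded, for some constants $S_i>0$. Then a subsequence converges locally uniformly on $\R^k\times(0,\infty)$ to a smooth solution of $\hat u_s+\Delta_\xi\hat u=0$.
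\end{corollary}

\begin{proof}
By \eqref{eq_omega} and \eqref{eq_rule} it suffices to prove the assertion for $\hat v_i=R_i^2v_i/S_i$. These functions are locally uniformly bounded and solve \eqref{eq_v}. Introduce a redundant variable $\xi_0\in(-1,1)$, and set
\[
f_i(\xi_0,\xi,t)=\hat v_i\big(\xi,\sqrt{\eps_i}\,\xi_0-t\big).
\]
Note that $\eps_i\leq1/q_i\to0$. On compact sets we have
\[
\partial_tf_i=\alpha:D^2f_i+b\cdot D_\xi f_i+cf_i,
\]
which is a uniformly parabolic equation in the $k+1$ space variables $(\xi_0,\xi)$. By the Krylov-Safonov estimate \cite{KS} the $f_i$ are locally uniformly H\"older continuous. Restricting to $\xi_0=0$, we see that the $\hat v_i$ subconverge locally uniformly. The operators in \eqref{eq_v} are degenerate elliptic in $(\xi,s)$, and their coefficients converge to those of $\partial_s+\Delta_\xi$. Hence the limit is a viscosity solution of $\hat v_s+\Delta_\xi\hat v=0$, and thus a smooth one.
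\end{proof}

\section{Barrier estimate}\label{sec_barrier}

Near the axis the profiles of two translators need not be comparable, and we return to graphical gauge. Averaging the coefficients along the segment from $\phi$ to $\tilde\phi$ would require control of their full Hessians. The following one-sided inequality avoids this, thanks to convexity.

\begin{lemma}[differential inequality]\label{lem_ineq}
Let $u$ be a variation of $\phi$, and let $f=u$ or $f=-u$. Then on $\{r>0\}$ we have
\[
a:D^2f\geq-\frac Cr|Df|,
\]
where $a=a(D\psi)$ for some admissible $\psi$.
\end{lemma}

\begin{proof}
Consider first $f=\tilde\phi-\phi$. Let $Q$ be the form $D^2\tilde\phi$, extended by zero to $\R^{n+1}$. Since $a(D\phi):D^2\tilde\phi=\operatorname{tr}Q-Q(\nu,\nu)$, equation \eqref{eq_trans} for $\phi$ and $\tilde\phi$ gives
\[
a(D\phi):D^2f=Q(\tilde\nu,\tilde\nu)-Q(\nu,\nu).
\]
Write $\nu=\cos\vartheta\,\tilde\nu+\sin\vartheta\,T$, where $\vartheta\in[0,\pi)$ and $T$ is a unit tangent vector of the graph of $\tilde\phi$. By Proposition \ref{prop_pinch} (pinching) and Proposition \ref{prop_grad} (gradient estimate) we have
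\[
Q(T,T)=\frac{\tilde A(T,T)}{\tilde H}\leq\frac1q,\qquad|Q(\tilde\nu,T)|=\frac{|\nabla_T\tilde H|}{\tilde H^2}\leq\frac Cq.
\]
Using also $Q(\tilde\nu,\tilde\nu)\geq0$, we infer that
\begin{align*}
Q(\nu,\nu)-Q(\tilde\nu,\tilde\nu)&=\sin^2\vartheta\,\big(Q(T,T)-Q(\tilde\nu,\tilde\nu)\big)+2\sin\vartheta\cos\vartheta\,Q(\tilde\nu,T)\\
&\leq\frac Cq\sin\vartheta.
\end{align*}
The number $\tilde W\sin\vartheta$ is the distance from $(-D\tilde\phi,1)$ to the line spanned by $(-D\phi,1)$, so it is at most $|Df|$. Moreover, $\tilde W\geq\tilde\phi_r\geq r/(2q)$. This proves the inequality with $\psi=\phi$. For $f=\phi-\tilde\phi$ we exchange the roles of the two translators.

Finally, for $u\in\cJ_\phi$ equation \eqref{eq_lin} says that $a(D\phi):D^2u=2Q(\nu,\dot\nu)$, where now $Q$ is the extension of $D^2\phi$. Here $\dot\nu$ is the variation of the unit normal, which is tangent to $M$ and satisfies $|\dot\nu|\leq|Du|/W$. So the same estimates apply.
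\end{proof}

\begin{proposition}[axis estimate]\label{prop_axis}
The following holds for $q$ large depending only on $k$. Let $R>0$, $x_0\in\R^k$ and $\delta\in(0,1]$, and set $D=\{|x-x_0|\leq R,\ \rho\leq\delta R^2\}$. Then every variation $u$ satisfies
\[
\sup_{\rho\leq\delta R^2}|u(x_0,\rho)|\leq\sup_{D\cap\{\rho=\delta R^2\}}|u|+5k\sqrt\delta\,\sup_D|u|.
\]
\end{proposition}

\begin{proof}
We can assume that $\sup_D|u|=1$. Let $f=\pm u$, and consider the barrier
\[
B=\frac{|x-x_0|^2}{R^2}+5k\Big(\sqrt\delta-\frac{r}{\sqrt{2q}\,R}\Big),
\]
which is nonnegative on $D$. We claim that $f-B$ attains its maximum over $D$ only on $\partial D$. The maximum is not attained on the axis, since there $f_r=0$ and $B_r<0$. Off the axis, the matrix $a$ from Lemma \ref{lem_ineq} (differential inequality) satisfies $a\leq\delta_{ij}$ and is the identity on the $q$ rotational directions. Hence $a:D^2r=q/r$ and $a:D^2|x-x_0|^2\leq2k$. At an interior maximum with $r>0$ we would thus get
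\[
-\frac C{rR}\Big(2+\frac{5k}{\sqrt{2q}}\Big)\leq-\frac Cr|DB|\leq a:D^2B\leq\frac{2k}{R^2}-\frac{5k\sqrt{q/2}}{rR}\leq-\frac{k\sqrt{q/2}}{rR},
\]
where in the last step we used that $r\leq\sqrt{2q}\,R$. For large $q$ this is impossible, which proves the claim.

On $\{|x-x_0|=R\}$ we have $f-B\leq0$, and on $\{\rho=\delta R^2\}$ we have $f-B\leq|u|$. Since $B\leq5k\sqrt\delta$ for $x=x_0$, the assertion follows.
\end{proof}

\section{The growth estimate}\label{sec_growth}

\begin{proof}[Proof of Theorem \ref{thm_growth} (growth estimate)]
Suppose that the theorem fails. Then there are variations $u_i$ in dimensions $q_i\to\infty$, and radii $L_i>0$, such that the function $m_i(R)=\sup_{\|X\|\leq R}|u_i|$ satisfies
\[
\Lambda_i:=\sup_{R\geq L_i}\frac{m_i(R)}{R^{5/2}}>i\,\frac{m_i(L_i)}{L_i^{5/2}}.
\]
Here $\Lambda_i<\infty$. For differences this follows from Proposition \ref{prop_profile} (profile estimates), and for elements of $\cJ_\phi$ it holds by definition. Choose $R_i\geq L_i$ with $m_i(R_i)\geq\frac12\Lambda_iR_i^{5/2}$, and set
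\[
\hat u_i(\xi,s)=\frac{u_i(R_i\xi,R_i^2s)}{\Lambda_iR_i^{5/2}}.
\]
Then
\begin{equation}\label{eq_hat}
|\hat u_i(\xi,s)|\leq\max\big\{(|\xi|^2+s)^{5/4},1/i\big\},
\end{equation}
and there are points $(\xi_i,s_i)$ with $|\xi_i|^2+s_i\leq1$ and $|\hat u_i(\xi_i,s_i)|\geq\frac12$.

By Corollary \ref{cor_heat} (heat limit) a subsequence converges on $\{s>0\}$ to a solution of $\hat u_s+\Delta_\xi\hat u=0$ with
\begin{equation}\label{eq_limit}
|\hat u|\leq(|\xi|^2+s)^{5/4}.
\end{equation}
Interior estimates on the cylinders $B_L(\xi)\times[s,s+L^2]$ give $|D^3_\xi\hat u(\xi,s)|\leq CL^{5/2-3}$ for large $L$. Hence $D_\xi^3\hat u=0$, and by the equation $\hat u=p(\xi)-s\Delta p$ for some polynomial $p$ of degree at most two. Applying \eqref{eq_limit} near the origin we see that $p=0$. Thus $\hat u_i\to0$ locally uniformly on $\{s>0\}$.

Now fix $\delta>0$ with $40k\sqrt\delta\leq\frac14$. By what we have just shown, $s_i<\delta$ for large $i$. On the set $\{|\xi-\xi_i|\leq1,\ s\leq\delta\}$ the bound \eqref{eq_hat} gives $|\hat u_i|\leq5^{5/4}<8$. Therefore, Proposition \ref{prop_axis} (axis estimate) yields
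\[
\tfrac12\leq|\hat u_i(\xi_i,s_i)|\leq\sup_{|\xi|\leq2}|\hat u_i(\xi,\delta)|+\tfrac14.
\]
For $i\to\infty$ this gives the desired contradiction.
\end{proof}

\section{Nonlinear theory}\label{sec_nonlinear}

We fix $n_0(k)$ so large that for $n\geq n_0(k)$ Theorem \ref{thm_growth} (growth estimate) applies with $k$ and also with $2k$ in place of $k$.

\subsection{Uniqueness and stability}

\begin{proof}[Proof of Theorem \ref{thm_stab} (stability)]
The spaces $E(\phi)$ and $E(\tilde\phi)$ intersect in dimension at least $n-2k$. So after a common rotation, $\phi$ and $\tilde\phi$ are admissible elements of $\cS_{2k}$. We use the norm $\|X\|$ that belongs to this splitting. By Theorem \ref{thm_growth} (growth estimate) it suffices to show that $u=\tilde\phi-\phi$ satisfies
\[
\sup_{\|X\|\leq1}|u|\leq C(n)|D^2u(0)|.
\]
Suppose this fails along a sequence $u_i$, in the fixed dimension $n$. Divide $u_i$ by $\sup_{\|X\|\leq1}|u_i|$. The resulting functions are locally uniformly bounded by the growth estimate. They solve linear elliptic equations whose coefficients are locally uniformly elliptic and smoothly bounded, by Corollary \ref{cor_compact} (compactness). So they subconverge smoothly to a function $u_\infty$ that vanishes at the origin together with its first and second derivatives. On the other hand, the growth estimate gives
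\[
\sup_{\|X\|\leq L}|u_\infty|\geq L^{5/2}/C\qquad\textrm{for all }L\leq1.
\]
This is impossible, since $u_\infty=O(|X|^3)$.
\end{proof}

In particular, an element of $\cS_k$ is determined by its Hessian at the origin.

\subsection{Conclusion}
For a symmetric $k\times k$ matrix $B$ set $\mu(B)=(1-\operatorname{tr}B)/(n-k)$, and consider the open convex set
\[
\cK=\{B:\ 0<B<\mu(B)I\}.
\]

\begin{proof}[Proof of Theorem \ref{thm_main} (classification)]
By Theorem \ref{thm_stab} (stability) the map $\kappa:\cS_k/\mathrm{O}(n)\to\Delta_k$ is injective. It is continuous, and its domain is compact by Corollary \ref{cor_compact} (compactness). So it remains to show that its image is dense.

Let $\cS^\circ$ be the set of all $\phi\in\cS$ with $E(\phi)=\{0\}\times\R^{n-k}$ that split off no line. By Theorem \ref{thm_BL}(2) it is homeomorphic to the open cone of positive definite $k\times k$ matrices. For $\phi\in\cS^\circ$ we have $D^2\phi(0)=B\oplus\mu(B)I$, where $B=D^2_x\phi(0)$. The map $\phi\mapsto B$ is continuous and injective, so by invariance of domain its image is open. By convexity and Proposition \ref{prop_mult} (tip multiplicity) we have $0\leq B<\mu(B)I$. Hence the image, being open, is contained in $\cK$.

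The image is also closed in $\cK$. Indeed, suppose $\phi_i\in\cS^\circ$ and $D_x^2\phi_i(0)\to B\in\cK$. Then a subsequence converges to some $\phi\in\cS_k$ with $D^2\phi(0)=B\oplus\mu(B)I$. This Hessian is positive definite, so $\phi$ splits off no line, and $E(\phi)=\{0\}\times\R^{n-k}$ by Proposition \ref{prop_mult} (tip multiplicity). Thus $\phi\in\cS^\circ$.

Since $\cK$ is connected, every $B\in\cK$ is attained. The corresponding tip curvatures are dense in $\Delta_k$, which concludes the proof.
\end{proof}

For $B\in\cK$ we denote by $\phi_B$ the unique element of $\cS^\circ$ with $D^2_x\phi_B(0)=B$.

\begin{proof}[Proof of Theorem \ref{thm_liouville} (Liouville theorem)]
Let $u\in\cJ_\phi$ be such that $u(\cdot,0)$ vanishes to third order at the origin. By symmetry we have $D_zu(0)=0$ and $D_xD_zu(0)=0$, and $D^2_zu(0)$ is a multiple of the identity. At the origin equation \eqref{eq_lin} reads $\Delta u(0)=0$, so this multiple is zero. Hence $u=O(|X|^3)$, and letting $L\to0$ in Theorem \ref{thm_growth} (growth estimate) gives $u=0$. This proves the first assertion.

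Now let $\phi=\phi_B$ with $B\in\cK$, and let $B_i\to B$ be such that $(B_i-B)/|B_i-B|\to\dot B$. By Theorem \ref{thm_stab} (stability) the quotients
\[
\frac{\phi_{B_i}-\phi_B}{|B_i-B|}
\]
are bounded by $C(n)(1+|X|)^{5/2}$. By elliptic estimates they subconverge smoothly to some $u\in\cJ_\phi$ with $u(0)=0$, $Du(0)=0$ and $D_x^2u(0)=\dot B$. By the first assertion, $u$ is uniquely determined by $\dot B$ and depends linearly on it. Hence $B\mapsto\phi_B$ is differentiable as a map into $C^m$ of any ball, for every $m$. The same compactness and uniqueness argument shows that the derivative is continuous in $B$.

Finally, the constant function and the derivatives $\partial_{x_j}\phi$ belong to $\cJ_\phi$. Since $B$ is invertible, their Taylor polynomials, together with those of the solutions just constructed, span all polynomials of degree at most two on $\R^k$. This finishes the proof of the theorem.
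\end{proof}

\end{document}
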